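\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{framework}[theorem]{Framework}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\dfn#1{\textbf{\textit{#1}}}
\def\endofproof{\nobreak\hfill$\blacksquare$\par\medskip}
\def\fp{\mathop{*}}
\def\ME#1{\overset{\mathrm{ME}}{\sim}_{#1}}
\def\gen#1{\langle #1\rangle}
\def\RR{\mathcal{R}}\def\SS{\mathcal{S}}\def\TT{\mathcal{T}}
\def\PP{\mathcal{P}}\def\QQ{\mathcal{Q}}\def\HH{\mathcal{H}}
\def\GG{\mathcal{G}}\def\EE{\mathcal{E}}\def\VV{\mathcal{V}}
\def\WW{\mathcal{W}}\def\CC{\mathcal{C}}\def\II{\mathcal{I}}
\def\FF{\mathbf{F}}\def\ZZ{\mathbb{Z}}
\def\D{\mathrm{D}}\def\cost{\mathrm{C}}\def\vol{\mathrm{vol}}
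\def\FI{$\mathcal{FI}$}\def\MFI{$\mathcal{MFI}$}

\begin{document}

\title{A Converse to Bass-Serre Rigidity and the Measure Equivalence Classification of Free Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alvarez and Gaboriau proved that measure equivalent free products of measurably freely indecomposable groups involve the same measure equivalence classes of factors. We replace this necessary condition by a complete classification, which also gives the possible indices and decides orbit equivalence. The invariants are a rank and the total volume of the factors in each class. The proof rests on an exact converse to their rigidity theorem for equivalence relations. We then remove the indecomposability assumption, and obtain a necessary and sufficient condition for the measure equivalence of any two finitely generated groups with infinitely many ends.
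\end{abstract}

\section{Introduction}

Kurosh's theorem classifies the free products of freely indecomposable groups up to isomorphism: the invariants are the list of the factors other than $\ZZ$ and the rank of the free part. For arbitrary factors, Baer and Levi \cite{BL36} showed that two decompositions of a group have isomorphic refinements. Coarser equivalences retain less. By Papasoglu and Whyte \cite{PW02}, the quasi-isometry class of a finitely generated accessible group with infinitely many ends records exactly the set of classes of its one-ended factors. This article determines what is recorded by Measure Equivalence (ME) and by Orbit Equivalence (OE).

The starting point is the work of Alvarez and Gaboriau \cite{AG12}. They introduced the \dfn{freely indecomposable} (\FI) equivalence relations and the \dfn{measurably freely indecomposable} (\MFI) groups, those whose free probability measure preserving (p.m.p.) actions are all \FI. They showed that non-amenable groups with first $\ell^2$-Betti number $\beta_1=0$ are \MFI. Their Bass-Serre rigidity theorem \cite[Th.~5.1]{AG12} implies that two measure equivalent free products of infinite {\MFI} groups have the same set of ME classes of factors \cite[Th.~1.5]{AG12}. This condition is not sufficient. Here is the exact condition in a simple case.

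\begin{theorem}\label{th:lattices}
Let $\Gamma_1,\dots,\Gamma_p,\Lambda_1,\dots,\Lambda_q$ be lattices in $\mathrm{SU}(n,1)$, with $n,p,q\geq2$. The groups $\Gamma_1*\cdots*\Gamma_p$ and $\Lambda_1*\cdots*\Lambda_q$ are ME if and only if
\[
\frac1{p-1}\sum_{i}\mathrm{covol}(\Gamma_i)=\frac1{q-1}\sum_{j}\mathrm{covol}(\Lambda_j).
\]
They are OE if and only if, in addition, $p=q$.
\end{theorem}

The general statement requires some notation. We never normalize measures, and isomorphisms preserve them. Two relations are \dfn{stably isomorphic}, written $\RR\simeq\SS$, if they have isomorphic restrictions to complete sections. We write $\kappa\RR$ for $\RR$ with its measure multiplied by $\kappa$, and $\RR_\alpha$ for the orbit relation of an action $\alpha$. Two countable groups are ME with \dfn{index} $\kappa$, written $\Gamma\ME{\kappa}\Lambda$, if they have free p.m.p. actions with $\RR_\alpha\simeq\kappa\RR_\beta$ (see \cite{Fur99,Gab05}). Then $\beta_q(\Gamma)=\kappa\beta_q(\Lambda)$ for all $q$ \cite{Gab02}. If the actions can be taken ergodic, we speak of an \dfn{ergodic coupling} of index $\kappa$. Two groups are OE exactly when they have an ergodic coupling of index $1$.

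Call an ME class $\CC$ \dfn{unimodular} if $G\ME{\kappa}G$ forces $\kappa=1$ for $G\in\CC$. In such a class we fix a group $G_\CC$, and let $\vol(G)$ be the only $\kappa$ with $G\ME{\kappa}G_\CC$. For instance, if $0<\beta_q(G)<\infty$, the class of $G$ is unimodular and $\vol$ is proportional to $\beta_q$ on it. In the other classes we put $\vol(G)=\infty$.

\begin{framework}\label{fr}
Let $\Gamma=\fp_{i\in I}\Gamma_i*\Gamma_0$ and $\Lambda=\fp_{j\in J}\Lambda_j*\Lambda_0$, where $I$ and $J$ are non-empty and at most countable, the $\Gamma_i$ and $\Lambda_j$ are infinite countable {\MFI} groups, and $\Gamma_0,\Lambda_0$ admit treeable free p.m.p. actions (they may be trivial, finite, amenable, free, \dots). Put
\[
r(\Gamma)=\#I+\beta_1(\Gamma_0)-\beta_0(\Gamma_0),\qquad
v_\CC(\Gamma)=\sum_{i\in I,\ \Gamma_i\in\CC}\vol(\Gamma_i),
\]
and likewise for $\Lambda$. These numbers lie in $[0,\infty]$.
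\end{framework}

\begin{theorem}[ME and OE classification]\label{th:ME}
In Framework~\ref{fr}, $\Gamma\ME{\kappa}\Lambda$ if and only if
\begin{equation}\label{eq:inv}
r(\Gamma)=\kappa\,r(\Lambda)\quad\text{and}\quad v_\CC(\Gamma)=\kappa\,v_\CC(\Lambda)\ \text{ for every ME class }\CC.
\end{equation}
If (\ref{eq:inv}) holds and $r(\Gamma)>0$, that is, if $\Gamma$ is not reduced to a single factor, there is an ergodic coupling of index $\kappa$. In particular, when $r(\Gamma)>0$, the groups are OE if and only if (\ref{eq:inv}) holds with $\kappa=1$.
\end{theorem}

\begin{example}
For $G=\FF_2\times\FF_2$, the groups $G*\FF_\infty$ and $G*G*\FF_\infty$ are ME, with $1/2$ as the only possible index, and neither is ME with the infinite free power of $G$. For $G=\FF_2\times\ZZ$, the three groups are OE.
\end{example}

The necessity of the conditions on $v_\CC$ is a short deduction from \cite[Th.~5.1]{AG12}. The main point is sufficiency. It was known when the factors can be paired with index $1$, by Gaboriau \cite[$\mathbf P_{\mathrm{ME}}\mathbf 6$]{Gab05}, and in cases where the groups are commensurable, such as \cite[Ex.~1.3]{AG12}. The closest classification we know of is due to Dumas, Huang, Kunnawalkam Elayavalli and Teryoshin \cite[Cor.~6.2]{DHKT26}. They treat finite free products of direct products of non-abelian free groups, by constructing isomorphic finite index subgroups. The classification of graph products by Escalier and Horbez \cite[Th.~1.2]{EH24} has hypotheses that exclude free products.

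In place of finite index subgroups, we rearrange the factors inside a given relation. A \dfn{decomposition} of an aperiodic relation is an expression $\RR=\fp_i\RR_i*\TT$, with each $\RR_i$ aperiodic on its domain and $\TT$ treeable. Its \dfn{core} is the disjoint union $\coprod_i\RR_i$. We denote by $|\RR_i|$ the measure of the domain of $\RR_i$, and by $\cost(\TT)$ the cost.

\begin{theorem}[Bass-Serre rigidity and its converse]\label{th:rel}
Let $\RR=\fp_i\RR_i*\TT$ be a decomposition of an ergodic p.m.p. relation, with {\FI} factors $\RR_i$. Let $(\SS_j)$ be a countable family of aperiodic {\FI} relations with $|\SS_j|\leq1$, and let $c\in[0,\infty]$. Then $\RR$ has a decomposition $\fp_j\SS'_j*\TT'$ with $\SS'_j\cong\SS_j$ and $\cost(\TT')=c$ if and only if
\[
\coprod_i\RR_i\simeq\coprod_j\SS_j\qquad\text{and}\qquad\sum_i|\RR_i|+\cost(\TT)=\sum_j|\SS_j|+c.
\]
\end{theorem}

The necessity of the first condition is the theorem of Alvarez and Gaboriau. As in their work, the factors need not be ergodic. The converse holds without indecomposability (Theorem~\ref{th:real}), and may be seen as a relative form of Hjorth's theorem on treeable relations \cite{Hjo06}. Its key step is to make the treeable part ergodic (Proposition~\ref{prop:erg}). A related fact, the existence of an aperiodic amenable free factor in a relation with an essential splitting, is due to Tucker-Drob and Wr\'obel \cite{TW24}.

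Indecomposability can also be removed from the criterion for groups. By Stallings' theorem, the next result covers all finitely generated groups with infinitely many ends, accessible or not.

\begin{theorem}[Arbitrary factors]\label{th:gen}
Let $\Gamma$ and $\Lambda$ be countable groups with $\beta_1<\infty$ that split non-trivially over finite subgroups and are not virtually cyclic. Write them, in any way, as fundamental groups of finite graphs of groups with finite edge groups, and let $(\Gamma_i)$ and $(\Lambda_j)$ be the infinite vertex groups. For $\kappa>0$, the following are equivalent:
\begin{enumerate}
\item $\Gamma\ME{\kappa}\Lambda$;
\item $\Gamma$ and $\Lambda$ have an ergodic coupling of index $\kappa$;
\item $\beta_1(\Gamma)=\kappa\beta_1(\Lambda)$ and $\Gamma*\FF_\infty\ME{\kappa}\Lambda*\FF_\infty$;
\item $\beta_1(\Gamma)=\kappa\beta_1(\Lambda)$, and there are free p.m.p. actions $\alpha_i$ of $\Gamma_i$ and $\alpha'_j$ of $\Lambda_j$ such that $\coprod_i\RR_{\alpha_i}$ and $\kappa\coprod_j\RR_{\alpha'_j}$ have decompositions with stably isomorphic cores.
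\end{enumerate}
\end{theorem}

\begin{corollary}[Cancellation]\label{cor:cancel}
Let $\Gamma$ and $\Lambda$ be finitely generated groups with infinitely many ends. If $\Gamma*\FF_n$ and $\Lambda*\FF_n$ are OE for some finite $n$, then $\Gamma$ and $\Lambda$ are OE.
\end{corollary}

Ioana's theorem on Cartan subalgebras \cite{Ioa15} carries the classification over to II$_1$ factors.

\begin{corollary}\label{cor:vN}
In Framework~\ref{fr}, assume $r(\Gamma)>0$. Then $\Gamma$ and $\Lambda$ have free ergodic p.m.p. actions with stably isomorphic (resp. isomorphic) crossed products if and only if (\ref{eq:inv}) holds for some $\kappa$ (resp. for $\kappa=1$).
\end{corollary}

Section~\ref{s:dec} sets up the operations on decompositions, and Section~\ref{s:BL} establishes the necessary conditions. The sufficient conditions are stated in Section~\ref{s:conv}. They are proved in Section~\ref{s:proofs}, together with the results above.

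\section{Free Product Decompositions}\label{s:dec}

\subsection{Generalities}

A \dfn{relation} is a Borel equivalence relation with countable classes that preserves a non-atomic $\sigma$-finite measure $\mu$ on a standard Borel space, its \dfn{domain} $\D(\RR)$. Null sets are neglected and families are at most countable. A subrelation may have a smaller domain, and we extend it by singletons when convenient. We write $[[\RR]]$ for the set of partial isomorphisms with graph in $\RR$.

We have $\RR=\fp_i\RR_i$ when the $\RR_i$ generate $\RR$ and no reduced path is closed. A reduced path is a sequence $x_0,\dots,x_n$, with $n\geq 1$, such that $x_{k-1}\neq x_k$, $(x_{k-1},x_k)\in\RR_{i_k}$ and $i_k\neq i_{k+1}$. The relation $\RR$ is {\FI} if, whenever $\RR=\fp_i\RR_i$, there are sets $U_i$ with $\RR|U_i=\RR_i|U_i$ whose $\RR$-saturations partition $\D(\RR)$.

A \dfn{graphing} $\Phi$ is a family of measure preserving partial isomorphisms. Its edges are the pairs $(\varphi,x)$, which join $x$ to $\varphi(x)$. The measure of the set of edges is the cost $\cost(\Phi)$. If this graph is a forest, $\Phi$ is a \dfn{treeing}. \emph{Whenever the generated relation $\gen\Phi$ appears as a term of a free product, it is understood that $\Phi$ is a treeing.} All treeings of a treeable relation $\TT$ of finite measure have the same cost $\cost(\TT)$. Treeability passes to restrictions and to free products. Finite and hyperfinite relations are treeable, and $\cost(\HH)=|\HH|$ if $\HH$ is aperiodic and hyperfinite \cite{Gab00}.

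We use the following standard facts in finite measure (see \cite{KM04}). An aperiodic relation has aperiodic restrictions, complete sections of arbitrarily small measure, and, for each $N$, a subrelation with the same domain whose classes all have $N$ points. Two sets with the same conditional measure over the invariant sets are matched by an element of $[[\RR]]$. Hence an ergodic relation is stably isomorphic to a relation of any prescribed finite measure, unique up to isomorphism.

\subsection{Slidings, Slicings and Moves}

Two operations are taken from \cite{AG12}. To \dfn{slice} $\SS$ is to write it as the free product of its restrictions to the pieces of an invariant partition. To \dfn{slide} $\SS$ to a complete section $U$ is to write $\SS=\SS|U*\gen\Phi$, where $\Phi$ joins each point outside $U$ to one equivalent point of $U$. Then $\cost(\Phi)=|\SS|-\mu(U)$. We need a third operation.

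\begin{lemma}[Moves]\label{lem:move}
Let $\RR=\QQ*\fp_k\SS_k*\gen\Phi$. This equality remains true, and $\cost(\Phi)$ is unchanged, if we simultaneously
\begin{itemize}
\item replace each $\SS_k$ by $f_k\SS_kf_k^{-1}$, where $f_k\in[[\QQ]]$ is defined on $\D(\SS_k)$;
\item replace the endpoints of the edges of $\Phi$, in a Borel way, by $\QQ$-equivalent points.
\end{itemize}
\end{lemma}
Proof: Form a graph whose vertices are the $\QQ$-classes and the $\SS_k$-classes. Each $x\in\D(\SS_k)$ gives an edge from $[x]_\QQ$ to $[x]_{\SS_k}$, and each edge of $\Phi$ joins the $\QQ$-classes of its endpoints. The equality says that this graph is a forest whose components correspond to the $\RR$-classes. The moves do not change the graph. The new edges form a graphing once they are split into countably many sets on which both endpoint maps are injective.\endofproof

The next lemma is a form of Alvarez's Kurosh theorem for restrictions \cite{Alv10}, with a count of costs as in \cite[Lem.~II.8]{Gab00}. The measure may be infinite.

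\begin{lemma}\label{lem:restr}
Let $\RR=\PP*\gen\Phi$ on $Z$, and let $Y$ be a complete section. There are sets $U_k$ whose $\PP$-saturations partition $\D(\PP)$, and maps $f_k\colon U_k\to Y$ in $[[\RR]]$, such that
\[
\RR|Y=\fp_k f_k(\PP|U_k)f_k^{-1}*\gen{\Phi'},\qquad
\sum_k\mu(U_k)+\cost(\Phi')+\mu(Z\setminus Y)=|\PP|+\cost(\Phi).
\]
If $\D(\PP)\subset Y$, one can take $\RR|Y=\PP*\gen{\Phi'}$.
\end{lemma}
Proof: Let $d(z)$ be the least number of steps from $z$ to $Y$, a step being an edge of $\Phi$ or a jump within a $\PP$-class. Slide $\PP$ to the set $A$ of points that minimize $d$ in their class, and add the new edges to $\Phi$. Every $z\notin Y$ now has an edge to a point where $d$ is smaller. Choose one. The chosen edges have measure $\mu(Z\setminus Y)$ and generate a relation $\QQ$ with fundamental domain $Y$. Let $\pi\colon Z\to Y$ be the associated retraction.

Partition $A$ into sets $A_k$ on which $\pi$ is injective, and let $U_k$ be $A_k$ minus the $\PP$-saturation of $\bigcup_{l<k}A_l$. Slide $\PP|A$ to $\bigcup_kU_k$ and slice it along the $U_k$. Finally move these slices and all the unchosen edges by $\pi$. We obtain $\RR=\QQ*\RR'$ with $\RR'$ supported on $Y$, hence $\RR|Y=\RR'$. Each operation preserves the sum of the cost and of the measures of the domains. If $\D(\PP)\subset Y$, take $U_1=A=\D(\PP)$.\endofproof

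\subsection{Types}

\begin{definition}
Let $\RR$ be aperiodic of finite measure. The \dfn{rank} of a decomposition $\RR=\fp_i\RR_i*\TT$ is
\[
\rho=\sum_i|\RR_i|+\cost(\TT)-|\RR|.
\]
We say that $\RR$ has \dfn{type} $(\PP,\rho)$ if it has a decomposition of rank $\rho$ whose core is stably isomorphic to $\PP$.
\end{definition}

A relation has many types in general, and the core may be empty. Slidings, slicings and moves preserve the rank and the stable isomorphism class of the core.

Let $b_q(\RR)$ be $|\RR|$ times the $q$-th $L^2$-Betti number of $\RR$ for the normalized measure. It is invariant under $\simeq$, and equals $\beta_q(G)$ for a free p.m.p. action of $G$ \cite{Gab02}. A core may have infinite measure, but it has complete sections of finite measure. Its types and its $b_1$ are by definition those of its restriction to such a section.

\begin{lemma}\label{lem:type}
Let $\RR$ have type $(\PP,\rho)$.
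\begin{enumerate}
\item $\RR$ is the restriction to a complete section of a relation of finite measure with a decomposition $\PP'*\gen\Phi$ of rank $\rho$, where $\PP'\simeq\PP$.
\item Every relation of finite measure stably isomorphic to $\RR$ has type $(\PP,\rho)$.
\item If $\PP=\QQ\sqcup\PP_2$ and $\QQ$ has type $(\PP_1,\rho_1)$, then $\RR$ has type $(\PP_1\sqcup\PP_2,\rho+\rho_1)$.
\item $b_1(\RR)=b_1(\PP)+\rho$.
\item If $\RR$ is ergodic and $\PP$ is non-empty, then $\RR\simeq\PP'*\gen\Phi$, where $\PP'\simeq\PP$ is defined on the whole space, which has finite measure, and $\cost(\Phi)=\rho$.
\end{enumerate}
\end{lemma}
Proof: 1. Slide the factors so that the core $\PP'$ has a domain $D$ of finite measure. Let $\iota\colon D\to\D(\RR)$ be the natural map, and consider $\RR*\gen\iota$ on $\D(\RR)\sqcup D$. Using $\gen\iota$, move each factor to its copy in $D$. The cost and the total measure have both increased by $\mu(D)$.

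2. A type passes from $\RR|Y$ to $\RR$ by sliding to $Y$. It passes from $\RR$ to $\RR|Y$ by item~1 and Lemma~\ref{lem:restr}.

3. In item~1, slice $\PP'$ into two parts stably isomorphic to $\QQ$ and $\PP_2$. By item~2, the first part has a decomposition of type $(\PP_1,\rho_1)$. Substitute it.

4. We may assume $\RR=\PP*\TT$ on $Z$. For relations extended to $Z$ by singletons, the quantity $b_1-b_0+\mu(Z)$ is additive under free products \cite[Prop.~6.1]{AG12}. Its value is $\cost(\TT)$ for $\TT$ \cite[Cor.~3.23]{Gab02}, $b_1(\PP)+|\PP|$ for $\PP$, and $b_1(\RR)+\mu(Z)$ for $\RR$.

5. In item~1, $\D(\PP')$ is a complete section by ergodicity. Restrict to it using Lemma~\ref{lem:restr}.\endofproof

\subsection{Extensions}\label{ss:ext}

An \dfn{extension} $\widetilde\RR\to\RR$ is a measure preserving map between the domains that sends each $\widetilde\RR$-class bijectively onto an $\RR$-class. Free products, treeings and free actions lift to extensions. An extension of $\RR|Y$, for a complete section $Y$, is the restriction of an extension of $\RR$, obtained by pulling back along a retraction onto $Y$. So extensions can be transported along stable isomorphisms. In particular, an extension of a relation of type $(\PP,\rho)$ has type $(\widetilde\PP,\rho)$ for some extension $\widetilde\PP$ of $\PP$.

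Write $\RR\approx\SS$ if $\RR$ and $\SS$ have stably isomorphic extensions. This is an equivalence relation, since two extensions of a relation have their fibered product as a common extension.

A \dfn{$G$-relation of mass $t$} is a relation stably isomorphic to the orbit relation of a free action of the group $G$ on a space of measure $t$. Its extensions are again $G$-relations of mass $t$. By taking product actions, any two $G$-relations of mass $t$ are related by $\approx$. Thus $\Gamma\ME\kappa\Lambda$ if and only if $\RR_\alpha\approx\kappa\RR_\beta$ for one, or for every, pair of free p.m.p. actions.

If $\RR$ is ergodic, almost every ergodic component of an extension of $\RR$, scaled to total measure $|\RR|$, is again an extension. Indeed, the images of the components are invariant measures whose average is ergodic. Therefore two ergodic $G$-relations of the same mass have stably isomorphic \emph{ergodic} extensions. It follows that couplings, and also ergodic couplings, can be composed, with multiplication of the indices.

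The last lemma of this section follows the idea of \cite[$\mathbf P_{\mathrm{ME}}\mathbf 6$]{Gab05}. Let $\II$ be the trivial relation on $[0,1]$.

\begin{lemma}\label{lem:ext}
\begin{enumerate}
\item Let $\RR=\fp_i\RR_i$ and let $\Omega$ be a standard probability space. For each $i$, let $\widetilde\RR_i$ be a relation on $\D(\RR_i)\times\Omega$ that extends $\RR_i$ via the projection. Then the $\widetilde\RR_i$ freely generate an extension of $\RR$.
\item If $\RR$ has type $(\PP,\rho)$ and $\widetilde\PP$ is an extension of $\PP$, then some extension of $\RR$ has type $(\widetilde\PP\times\II,\rho)$.
\end{enumerate}
\end{lemma}
Proof: 1. Paths lift, so the projection maps classes onto classes. A reduced path projects to a reduced path, so its endpoints have distinct projections.

2. Transport $\widetilde\PP$ to the core of the decomposition. This gives an extension $\widetilde\RR_i$ of each factor $\RR_i$. The conditional measures of $\widetilde\RR_i\times\II$ over $\D(\RR_i)$ are non-atomic, so by Rokhlin's theorem its domain is $\D(\RR_i)\times[0,1]$. Apply item~1 to these relations and to $\TT\times\II$.\endofproof

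\section{A Theorem \`a la Baer-Levi}\label{s:BL}

Two decompositions of $\RR$ are \dfn{conjugate} if there is an isomorphism between complete sections of their cores that keeps each point in its $\RR$-class. No ergodicity is assumed in this section.

\begin{proposition}\label{prop:rank}
Conjugate decompositions have the same rank.
\end{proposition}

When $b_1(\RR)<\infty$, this follows from Lemma~\ref{lem:type}(4). In general we use a relative version of the dimension count for treeings of \cite{Gab02}.

\medskip\noindent
Proof: After sliding, both cores are identified with one relation $\PP$ of finite measure, and the two maps $\iota,\iota'\colon\D(\PP)\to\D(\RR)$ take $\RR$-equivalent values. The construction of Lemma~\ref{lem:type}(1) thus produces the same relation twice:
\[
\PP*\gen\Phi=\PP*\gen{\Phi'}.
\]
Let $E$ and $E'$ be the edge sets of $\Phi$ and $\Phi'$. By symmetry, it suffices to show $\mu(E)\leq\mu(E')$.

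In each class, $E$ and $E'$ define two trees on the same vertex set, namely the $\PP$-classes, singletons included. Send each oriented edge of one tree to the signed sum of the edges along the path joining its endpoints in the other tree. This defines mutually inverse linear maps $A$ and $B$ between the finitely supported functions on $E$ and on $E'$.

The pairs $(e,e')$ at which $A$ or $B$ has a non-zero entry form a locally countable Borel bipartite graph. Write it as an increasing union of Borel subgraphs of bounded degree, and let $A_n,B_n$ be the corresponding truncations of the matrices. Their entries lie in $\{0,\pm1\}$, so for each $n$ they are bounded on $\ell^2$, uniformly in the class. Let $E_n$ be the set of $e\in E$ such that $B_nA_n\delta_e=\delta_e$. As the columns of $A$ and $B$ are finite, each $e$ lies in $E_n$ for all large $n$.

In each class, $A_n$ is bounded below on $\ell^2(E_n)$. The polar part of this restriction is an isometry $u\colon\ell^2(E_n)\to\ell^2(E')$ with Borel matrix coefficients. Let $e\in E_n$ send the mass $|\langle u\delta_e,\delta_{e'}\rangle|^2$ to $e'$. Each $e$ sends a total mass $1$, and each $e'$ receives at most $1$. Invariance of the measure gives $\mu(E_n)\leq\mu(E')$, and we let $n\to\infty$.\endofproof

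\begin{corollary}\label{cor:FI}
If $\RR$ has types $(\VV,\rho)$ and $(\VV',\rho')$, where $\VV$ and $\VV'$ are disjoint unions of {\FI} relations, then $\VV\simeq\VV'$ and $\rho=\rho'$.
\end{corollary}
Proof: Free indecomposability clearly passes to disjoint unions, and it is preserved by restrictions and stable isomorphisms \cite[\S4.2]{AG12}. So both decompositions have {\FI} factors. By \cite[Th.~5.1]{AG12}, applied to the identity map, the factors can be sliced so that the slices correspond bijectively, and corresponding slices are stably isomorphic through elements of $[[\RR]]$. This means that the decompositions are conjugate.\endofproof

For arbitrary factors, rigidity takes the form of a common refinement.

\begin{theorem}\label{th:BL}
If $\RR$ has types $(\VV,\rho)$ and $(\VV',\rho')$, then $\VV$ and $\VV'$ have types $(\PP,a)$ and $(\PP,a')$ with the same $\PP$ and with $\rho+a=\rho'+a'$.
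\end{theorem}
Proof: Attaching both cores as in Lemma~\ref{lem:type}(1), we may assume that $\RR=\VV*\gen\Phi=\VV'*\gen{\Phi'}$ on a space $Z$. Give $\RR\subset Z\times Z$ its usual $\sigma$-finite measure. Let $\QQ$ be the restriction of $\VV\times\VV'$ to the set $W=\RR\cap(\D(\VV)\times\D(\VV'))$.

Let $g_0=\mathrm{id},g_1,\dots$ enumerate a group of automorphisms generating $\RR$. Let $M$ be the set of pairs $(g_ny,y)$ such that $g_ny$ lies in $\D(\VV)$ and is not $\VV$-equivalent to any $g_my$ with $m<n$. For each $\VV$-class $C$ and each $y$ in the $\RR$-class containing $C$, the set $M$ meets $C\times\{y\}$ exactly once. Declare $(x,y)$ and $(x',y')$ in $M$ equivalent when $(x,x')\in\VV$, and call this relation $\widetilde\RR$. The second projection maps its classes bijectively onto $\RR$-classes. So the second decomposition of $\RR$ lifts:
\[
\widetilde\RR=\QQ|(M\cap W)*\gen{\widetilde\Phi'}.
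\]
The set $M\cap W$ is a complete section of $\QQ$. The diagonal of $\D(\VV)$ is a complete section of $\widetilde\RR$, on which $\widetilde\RR$ induces $\VV$. Lemma~\ref{lem:restr} therefore gives $\VV=\fp_k\VV_k*\TT$, with $\TT$ treeable and $\coprod_k\VV_k\simeq\QQ$. This stable isomorphism sends $(x,y)$ to a point of $[x]_\VV$.

Symmetrically, $\VV'=\fp_l\VV'_l*\TT'$ with $\coprod_l\VV'_l\simeq\QQ$, and $(x,y)$ is sent into $[y]_{\VV'}$. The resulting stable isomorphism $\coprod_k\VV_k\simeq\coprod_l\VV'_l$ keeps points in their $\RR$-classes. It matches the aperiodic parts, because the factors have finite measure. Slice off the finite classes and add them to $\TT$ and $\TT'$. We obtain decompositions of $\VV$ and $\VV'$ whose substitution into $\RR$ gives two conjugate decompositions. Their ranks $\rho+a$ and $\rho'+a'$ agree by Proposition~\ref{prop:rank}.\endofproof

\section{The Converse to Bass-Serre Rigidity}\label{s:conv}

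In an ergodic relation, the core and the rank are the only constraints on a rearrangement of the factors.

\begin{theorem}[Realization]\label{th:real}
Let $\RR$ be ergodic, of finite measure and of type $(\PP,\rho)$ with $0<\rho\leq\infty$. Let $(\SS_j)$ be a family of aperiodic relations and $(\EE_l)$ a family of finite relations, each of measure at most $|\RR|$. Assume that
\[
\coprod_j\SS_j\simeq\PP\qquad\text{and}\qquad\sum_j|\SS_j|+\sum_l\cost(\EE_l)=|\RR|+\rho.
\]
Then $\RR=\fp_j\SS'_j*\fp_l\EE'_l$ with $\SS'_j\cong\SS_j$ and $\EE'_l\cong\EE_l$.
\end{theorem}

\begin{corollary}\label{cor:act}
Let $(\alpha_j)_{j\in J}$ be free actions of infinite groups $G_j$ on spaces of measure $t$, and let $k\in\{0,1,\dots,\infty\}$ with $\#J+k>1$. Every ergodic relation of type $\bigl(\coprod_j\RR_{\alpha_j},\,t(\#J+k-1)\bigr)$ is stably isomorphic to the orbit relation of a free action of $\fp_jG_j*\FF_k$ on a space of measure $t$, whose restriction to each $G_j$ is conjugate to $\alpha_j$.
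\end{corollary}
Proof: Pass to a stably isomorphic relation of measure $t$. Apply Theorem~\ref{th:real} to the $\RR_{\alpha_j}$ and to $2k$ orbit relations of free actions of $\ZZ/2\ZZ$. Taken in pairs, the latter generate aperiodic hyperfinite relations, and these come from free actions of $\ZZ$.\endofproof

For groups, it is enough that the factors have a common refinement.

\begin{theorem}\label{th:groups}
Let $\Gamma$ and $\Lambda$ be infinite countable groups. Assume that some $\Gamma$-relation of mass $1$ has type $(\PP,\rho)$, that some $\Lambda$-relation of mass $\kappa$ has type $(\PP',\rho')$, and that $\PP\approx\PP'$.
\begin{enumerate}
\item The groups $\Gamma*\FF_\infty$ and $\Lambda*\FF_\infty$ have an ergodic coupling of index $\kappa$.
\item Assume moreover that $\rho=\rho'<\infty$, and that $\Gamma$ and $\Lambda$ split non-trivially over finite subgroups and are not virtually cyclic. Then $\Gamma$ and $\Lambda$ have an ergodic coupling of index $\kappa$.
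\end{enumerate}
\end{theorem}

Our proof of item~2 needs both the splittings and the finiteness of the rank, so we leave the following open.

\begin{question}
In Theorem~\ref{th:gen}, does condition 3 still imply condition 1 for one-ended finitely generated groups? Does it for finite free products with $\beta_1=\infty$?
\end{question}

\section{Proofs}\label{s:proofs}

\subsection{Preliminaries}

\begin{proposition}\label{prop:erg}
Let $\RR$ be ergodic, of finite measure and of type $(\PP,\rho)$ with $\rho>0$. Then $\RR$ has a decomposition $\PP'*\TT$ of rank $\rho$, where $\PP'\simeq\PP$ and $\TT$ is ergodic on the whole of $\D(\RR)$.
\end{proposition}
Proof: We may assume that $\PP$ is non-empty. All the operations below preserve the type.

It suffices to decompose some relation stably isomorphic to $\RR$ in this way. Indeed, we can then slide $\PP'$ until $|\PP'|\leq|\RR|$, and adjust the total measure to $|\RR|$. To enlarge the space, attach each new point by one edge. To shrink it, slide $\TT$ to a set containing $\D(\PP')$ and restrict to that set. The treeable part stays ergodic, and the resulting relation is isomorphic to $\RR$.

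\smallskip
a) \emph{We make the treeable part aperiodic.} By Lemma~\ref{lem:type}(5), assume that $\RR=\PP*\gen\Phi$, with $\D(\PP)=\D(\RR)$ and $\cost(\Phi)>0$. Let $Y_0$ be the set of endpoints of edges. The union of the $\PP$-classes that miss $Y_0$ is $\RR$-invariant and not conull, so it is null. Choose a subrelation of $\PP|Y_0$ that partitions $Y_0$ into pairs, and a fundamental domain $Y$ for it. Move each endpoint to the representative of its pair, slide $\PP$ to $Y$, and restrict. We get $\RR|Y=\PP|Y*\TT_1$, where $\TT_1$ has a treeing in which every point of $Y$ has degree at least $2$. So $\TT_1$ is aperiodic on $Y$.

Choose now $U\subset Y$ and a bijection $\varphi\colon U\to Y\setminus U$ in $[[\PP]]$. Then
\[
\RR|Y=\PP|U*\TT_1*\gen\varphi.
\]
Let $G$ be a countable group of automorphisms of $U$ generating $\PP|U$. Rescale so that $\mu(Y)=1$, and let $\mathbb E$ be the conditional expectation onto the $\TT_1$-invariant functions.

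\smallskip
b) \emph{For $A\subset U$, $g\in G$, $0<\delta<1$ and $\eta>0$, there is $A'\subset A$ such that}
\begin{equation}\label{eq:thin}
\|\mathbb E(1_{hA'}-\delta1_{hA})\|_1\leq\eta\qquad\text{for }h=g\text{ and }h=\varphi.
\end{equation}
Take a subrelation of $\TT_1$ on $Y$ with classes of $N$ points. Let $\mathbb E_N$ be its conditional expectation, and partition $Y$ into $N$ fundamental domains $D_a$ for it. Partition $A$ into the sets $C=A\cap g^{-1}D_a\cap\varphi^{-1}D_b$. For both maps $h$,
\[
\|\mathbb E1_{hC}\|_2^2\leq\|\mathbb E_N1_{hC}\|_2^2=\mu(C)/N.
\]
Let $A'$ be a random union of the sets $C$, each kept independently with probability $\delta$. The mean value of $\|\mathbb E(1_{hA'}-\delta1_{hA})\|_2^2$ is $\delta(1-\delta)\sum_C\|\mathbb E1_{hC}\|_2^2\leq1/N$. So some choice satisfies (\ref{eq:thin}) as soon as $2/N\leq\eta^2$.

\smallskip
c) \emph{We move the edges of $\varphi$.} Let $(A_n,g_n)_{n\geq1}$ list, infinitely often, every pair $(A,g)$ with $g\in G$ and $A$ in a countable algebra generating the Borel sets of $U$. Apply b) to $(A_n,g_n)$ with $\delta_n=2^{-n^2}$ and $\eta_n=\delta_n/n$, and call the result $A'_n$. Integrating in (\ref{eq:thin}) gives $\mu(A'_n)\leq2\delta_n$. The sets $B_n=A'_n\setminus\bigcup_{m>n}A'_m$ are thus disjoint and satisfy $\mu(A'_n\setminus B_n)=o(\delta_n)$.

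For $x\in B_n$, replace the edge $(x,\varphi x)$ by $(g_nx,\varphi x)$, and keep the other edges of $\varphi$. Let $\TT$ be generated by $\TT_1$ and the resulting edges. By Lemma~\ref{lem:move}, $\TT$ is treeable and $\RR|Y=\PP|U*\TT$.

Let $f$ be the indicator function of a $\TT$-invariant set. Then $f=\mathbb Ef$, and $f\circ g_n=f\circ\varphi$ on $B_n$. By (\ref{eq:thin}),
\[
\delta_n\Bigl|\int_{A_n}(f\circ g_n-f\circ\varphi)\Bigr|
\leq2\eta_n+\Bigl|\int_{A'_n}(f\circ g_n-f\circ\varphi)\Bigr|
\leq2\eta_n+\mu(A'_n\setminus B_n)=o(\delta_n).
\]
Each pair occurs infinitely often, so $f\circ g=f\circ\varphi$ on $U$ for all $g\in G$, including the identity. Hence $f$ is invariant under $\TT_1$, $\varphi$ and $G$, which generate the ergodic relation $\RR|Y$. It follows that $f$ is constant and $\TT$ is ergodic.\endofproof

Tucker-Drob proved that an ergodic locally countable p.m.p. graph contains an ergodic hyperfinite subgraph (see \cite{Tse22} for a proof, and \cite{MT17} for the application to Hjorth's theorem). Applied to a treeing, this writes every ergodic treeable relation of finite measure as
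\begin{equation}\label{eq:H}
\TT=\HH*\gen\Psi,\qquad\HH\text{ ergodic hyperfinite on }\D(\TT),\qquad\cost(\Psi)=\cost(\TT)-|\TT|.
\end{equation}

\begin{lemma}\label{lem:finite}
Let $\TT$ be an ergodic treeable relation on a probability space $X$. Let $(\EE_l)$ be finite relations with $|\EE_l|\leq1$ and $\sum_l\cost(\EE_l)=\cost(\TT)$. Then $\TT$ is the free product of subrelations isomorphic to the $\EE_l$.
\end{lemma}
Proof: A finite relation is determined up to isomorphism by the measure of its classes of each size, and its cost is smaller than its measure. Since $\cost(\TT)\geq1$, we can slice $\EE_l=\EE^0_l\sqcup\EE^1_l$ so that $\EE^0_l$ has no singleton class and $\sum_l\cost(\EE^0_l)=1$. At least two of the $\EE^0_l$ are non-empty. We use (\ref{eq:H}).

\smallskip
a) \emph{The relation $\HH$ is a free product of copies of the $\EE^0_l$.} A \emph{placement} consists of a non-null set $X'\subset X$, a free product decomposition $\HH|X'=\fp_l\GG_l$, and an isomorphism of each $\GG_l$ with a possibly empty slice of $\EE^0_l$. It satisfies $\sum_l\cost(\GG_l)=\mu(X')$. So it is enough to find a placement with $X'=X$.

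Call $l$ \emph{unfinished} if its slice is not all of $\EE^0_l$. If $l$ is unfinished and $\D(\GG_l)\neq X'$, the placement can be enlarged. Take a class size $n$ that occurs in the rest of $\EE^0_l$, and a small set $A\subset X'\setminus\D(\GG_l)$. Take $n-1$ maps in $[[\HH]]$ from $A$ onto disjoint subsets of $X\setminus X'$. These define new classes of $\GG_l$, and we add their points to $X'$.

To construct a first placement, choose two indices, say $1$ and $2$, and class sizes $n_1,n_2$ that occur in $\EE^0_1,\EE^0_2$. By Dye's theorem, for every non-null set $Y$ the relation $\HH|Y$ comes from a free action of $\gen a*\gen b=\ZZ/2\ZZ*\ZZ/2\ZZ$. For small $Y$, use $[[\HH]]$ to add $n_1-2$ new points to each $a$-orbit and $n_2-2$ new points to each $b$-orbit. This is a placement.

If only two of the $\EE^0_l$ are non-empty and all their classes are pairs, both have measure $1$, and $Y=X$ finishes the proof. Otherwise we can start from a placement that uses a class size at least $3$ or, after one enlargement, three indices. Increasing unions of placements are placements, so by exhaustion we can extend it to a maximal one.

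Suppose that $X'\neq X$. Then some index is unfinished. If it were the only one, the rest of $\EE^0_l$ would have cost $1-\mu(X')$. But $\D(\GG_l)=X'$ by maximality, so this rest has measure at most $1-\mu(X')$, which is impossible. Hence two indices are unfinished. The two corresponding relations $\GG_l$ have domain $X'$, so each has cost at least $\mu(X')/2$. All their classes must then be pairs, and all the other $\GG_l$ must be empty. This contradicts the choice of the first placement.

\smallskip
b) \emph{We obtain the $\EE^1_l$ from $\Psi$.} For each $l$ and $n$, let $m_{l,n}$ be the measure of a fundamental domain for the classes of size $n$ of $\EE^1_l$. Choose sets $A_{l,n,1},\dots,A_{l,n,n}$ of measure $m_{l,n}$. As $|\EE_l|\leq1$, all the sets with a given $l$ can be taken disjoint from one another and from $\D(\GG_l)$.

We have $\sum_{l,n}(n-1)m_{l,n}=\cost(\Psi)$. Partition the edges of $\Psi$ into sets of measure $m_{l,n}$, indexed by the triples $(l,n,p)$ with $2\leq p\leq n$. Since $\HH$ is ergodic, Lemma~\ref{lem:move} allows us to move the edges with index $(l,n,p)$ so that they define a bijection $A_{l,n,1}\to A_{l,n,p}$. Together with $\GG_l$ and the singletons of $A_{l,1,1}$, the edges with first index $l$ now generate a copy of $\EE_l$.\endofproof

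\subsection{Proof of Theorem~\ref{th:real}}

Assume $|\RR|=1$. Apply Proposition~\ref{prop:erg}, then slide and slice $\PP'$. We obtain $\RR=\fp_j\PP_j*\TT$, where $\TT$ is treeable and still ergodic, and $\PP_j$ is identified with $\SS_j|U_j$ for some complete section $U_j$ of $\SS_j$.

Sliding $\SS_j$ gives $\SS_j=\SS_j|U_j*\GG_j$, where $\GG_j$ has domain $\D(\SS_j)$ and fundamental domain $U_j$. So $\GG_j$ is finite, of cost $|\SS_j|-\mu(U_j)$. Since $\sum_j\mu(U_j)\leq1$,
\[
\cost(\TT)=1+\rho-\sum_j\mu(U_j)=\sum_j\cost(\GG_j)+\sum_l\cost(\EE_l).
\]
By Lemma~\ref{lem:finite}, $\TT=\fp_j\GG'_j*\fp_l\EE'_l$ with $\GG'_j\cong\GG_j$ and $\EE'_l\cong\EE_l$.

By ergodicity, there is $f_j\in[[\TT]]$ from $U_j$ onto a fundamental domain of $\GG'_j$, such that $[f_jx]_{\GG'_j}$ and $[x]_{\GG_j}$ have the same size for all $x$. This map extends to an isomorphism $\GG_j\to\GG'_j$. By Lemma~\ref{lem:move},
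\[
\RR=\fp_j\bigl(f_j\PP_jf_j^{-1}*\GG'_j\bigr)*\fp_l\EE'_l,
\]
and the extension of $f_j$ carries $\SS_j$ onto the $j$-th bracket.\endofproof

\subsection{Proof of Theorem~\ref{th:groups}}

We first couple $\Gamma*\FF_k$ with $\Lambda*\FF_k$ for a large $k$. We then cut the vertex actions of $\Gamma$ into $N$ slices and convert these into vertex actions of $\Lambda$, one at a time. Each conversion borrows a rank of order $k/N$ and gives it back, so no extra free factor is needed when $N$ is large. Two lemmas prepare this.

\begin{lemma}\label{lem:group}
Let $\RR$ be ergodic of type $(\PP_1\sqcup\PP_2,\rho)$, and let $0<\rho_1<\rho<\infty$. Then $\RR$ has a decomposition $\QQ*\PP'_2*\TT$ of rank $\rho-\rho_1$, where $\PP'_2\simeq\PP_2$, and $\QQ$ is ergodic on $\D(\RR)$ and has type $(\PP_1,\rho_1)$.
\end{lemma}
Proof: Apply Proposition~\ref{prop:erg}, slice and slide, and use (\ref{eq:H}). This gives $\RR=\PP'_1*\PP'_2*\HH*\gen\Psi$, with $\PP'_i\simeq\PP_i$, $|\PP'_1|\leq\rho_1$ and $|\PP'_2|\leq\rho-\rho_1$. Here $\rho=|\PP'_1|+|\PP'_2|+\cost(\Psi)$. Take a set of edges $\Psi_1\subset\Psi$ of measure $\rho_1-|\PP'_1|$, and let $\QQ=\PP'_1*\HH*\gen{\Psi_1}$.\endofproof

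Let the infinite group $G$ be the fundamental group of a finite graph of groups, with vertex groups $G_v$ and finite edge groups $G_e$. Put
\[
r_G=\sum_e\frac1{\#G_e}-\sum_v\frac1{\#G_v}.
\]
For a non-trivial splitting with one edge, $r_G>0$ unless $G$ is virtually cyclic. A \dfn{vertex relation of mass $t$} is a disjoint union, over the infinite $G_v$, of $G_v$-relations of mass $t$.

\begin{lemma}\label{lem:gog}
\begin{enumerate}
\item If $\alpha$ is a free action of $G$ on a space of measure $t$, then $\RR_\alpha$ has type $\bigl(\coprod_{\#G_v=\infty}\RR_{\alpha|G_v},\ t\,r_G\bigr)$.
\item Assume that the graph has one edge and that $r_G>0$. If $\VV$ is a vertex relation of mass $t$, every ergodic relation of type $(\VV,t\,r_G)$ is a $G$-relation of mass $t$.
\end{enumerate}
\end{lemma}
Proof: Let $G$ act on $X$, with all vertex groups acting freely. Consider the graph whose vertices are the orbits of the $G_v$ and whose edges are the orbits of the $G_e$. Its component above $Gx$ is the quotient of the Bass-Serre tree by the stabilizer of $x$, which acts freely on that tree \cite{Ser77}. So the action of $G$ is free if and only if this \emph{orbit graph} is a forest.

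1. Take one copy $X_v$ of $X$ for each vertex, and pull $\RR_\alpha$ back to $\coprod_vX_v$. For an edge $e$ from $v$ to $w$, restrict its stable letter (the identity on a maximal subtree) to a fundamental domain of $G_e$, and view it as a partial map from $X_v$ to $X_w$. Let $\Phi$ consist of these maps. As the orbit graph is a forest, the pulled back relation is $\fp_v\RR_{\alpha|G_v}*\gen\Phi$. We have $\cost(\Phi)=\sum_et/\#G_e$, and each finite $G_v$ contributes a treeable factor of cost $t-t/\#G_v$. The rank is therefore $t\,r_G$.

2. Let $K$ be the edge group. We may assume that the given relation $\RR$ lives on a space $Y$ of measure $t/\#K$. For each vertex, take a free action $\alpha_v$ of $G_v$ on a space $X_v$ of measure $t$, namely the one provided by $\VV$ if $G_v$ is infinite. Let $\SS_v$ be the restriction of $\RR_{\alpha_v}$ to a fundamental domain of $K$. It has measure $\mu(Y)$, and is either aperiodic or finite of cost $\mu(Y)-t/\#G_v$.

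Suppose $G=G_v*_KG_w$. Theorem~\ref{th:real} gives $\RR=\SS_v*\SS_w$, after suitable identifications of the two fundamental domains with $Y$. These identify $X_v$ and $X_w$ with $K\times Y$, equivariantly for $K$, and so define an action of $G$.

Suppose $G=\gen{G_v,u\mid uku^{-1}=\theta(k),\ k\in K}$. Apply Theorem~\ref{th:real} to $\SS_v$ and two free actions of $\ZZ/2\ZZ$. We get $\RR=\SS_v*\gen\psi$, where $\psi$ is an aperiodic automorphism of $Y\subset X_v$. Fundamental domains of $K$ and $\theta(K)$ both have conditional measure $1/\#K$ over the $G_v$-invariant sets. So some $h\in[[\RR_{\alpha_v}]]$ maps $Y$ onto a fundamental domain of $\theta(K)$. The formula $u(ky)=\theta(k)h\psi(y)$ extends $\alpha_v$ to an action of $G$.

In both cases the orbit relation restricts to $\RR$ on $Y$. The orbit graph is the forest attached to the decomposition of $\RR$ in the proof of Lemma~\ref{lem:move}, so the action is free.\endofproof

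We turn to the proof of Theorem~\ref{th:groups}.

\smallskip
a) \emph{A coupling with free factors added.} By Lemma~\ref{lem:ext}(2), we may assume $\PP\simeq\PP'$. By Lemma~\ref{lem:type}(1) and sliding, the two relations may then be taken of the form
\[
\RR_1=\PP*\gen{\Phi_1}\ \text{ on }Z_1,\qquad\RR_2=\PP*\gen{\Phi_2}\ \text{ on }Z_2,
\]
with $Z_1\cap Z_2=\D(\PP)$ and with ranks $\rho$ and $\rho'$. Let $\Phi_3$ be any graphing on $Z=Z_1\cup Z_2$ that contains an ergodic automorphism of $Z$.

The relation $\RR_1$ is isomorphic to a restriction of the orbit relation of a free action of $\Gamma\times\ZZ$ on some space $X\times\ZZ$. So there is a cocycle $c\colon\RR_1\to\Gamma\times\ZZ$ with $c(x,y)\neq1$ whenever $x\neq y$. Let $F$ be the free group on letters $a_\varphi$, for $\varphi\in\Phi_2\sqcup\Phi_3$. Let $\Omega$ carry a free p.m.p. action of $(\Gamma\times\ZZ)*F$. Lift $\RR_1$ and the maps $\varphi$ to $Z\times\Omega$ by
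\[
(y,\omega)\sim(x,c(x,y)\omega),\qquad\widetilde\varphi(z,\omega)=(\varphi z,a_\varphi\omega).
\]
A reduced path in these lifts multiplies $\omega$ by a non-empty reduced word, so it is not closed. The lifts thus generate a free product
\[
\QQ=\widetilde\PP*\gen{\widetilde\Phi_1}*\gen{\widetilde\Phi_2}*\gen{\widetilde\Phi_3}.
\]
By Lemma~\ref{lem:ext}(1), $\widetilde\RR_i=\widetilde\PP*\gen{\widetilde\Phi_i}$ is an extension of $\RR_i$ for $i=1,2$.

Since $\Phi_3$ is ergodic, almost every ergodic component of $\QQ$, scaled to total measure $\mu(Z)$, projects onto the measure of $Z$. Replace the measure by such a component. Now $\QQ$ is ergodic, and $\widetilde\RR_i$ is still an extension of $\RR_i$. The decomposition of $\QQ$ with the single factor $\widetilde\RR_1$ has rank
\[
\mu(Z_1)+\cost(\Phi_2)+\cost(\Phi_3)-\mu(Z)=|\PP|+\cost(\Phi_2)-\mu(Z_2)+\cost(\Phi_3)=\rho'+\cost(\Phi_3).
\]
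The one with the single factor $\widetilde\RR_2$ has rank $\rho+\cost(\Phi_3)$. Taking $\cost(\Phi_3)=\infty$ and applying Corollary~\ref{cor:act} twice proves item~1.

\smallskip
b) \emph{Setting up item 2.} Choose $\Phi_3$ so that $k=\rho+\cost(\Phi_3)$ is a positive integer. Fix non-trivial one-edge splittings of $\Gamma$ and $\Lambda$ over finite groups, and put $r=r_\Gamma>0$ and $s=\kappa r_\Lambda>0$. By Corollary~\ref{cor:act}, $\QQ$ is a $(\Gamma*\FF_k)$-relation of mass $1$. By Lemmas~\ref{lem:gog}(1) and~\ref{lem:type}(3), it also has type $(\WW,k+s)$, where $\WW$ is a vertex relation of mass $\kappa$ for $\Lambda$.

Choose $N$ with $(k+r)/N<\min(r,s)$, and put $r_l=r+l(s-r)/N$. We construct ergodic relations $\SS_0,\dots,\SS_N$, each an extension of the previous one, such that $\SS_l$ has a decomposition of rank $r_l$ whose core is the disjoint union of
\begin{itemize}
\item $N-l$ vertex relations of mass $1/N$ for $\Gamma$, and
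\item $l$ vertex relations of mass $\kappa/N$ for $\Lambda$.
\end{itemize}

Let $V$ be the vertex set of the Bass-Serre tree of $\Gamma$. Let $\SS_0$ be the orbit relation of the shift action of $\Gamma$ on $[0,1]^\Gamma\times\{1,\dots,N\}^V$, with the uniform product measure. This action is free, and it is ergodic because all orbits in $V$ are infinite. A vertex group preserves the coordinate of its vertex, so it has $N$ disjoint invariant sets of measure $1/N$. Lemma~\ref{lem:gog}(1) shows that $\SS_0$ is as required.

\smallskip
c) \emph{The inductive step.} Let $l<N$. Write the core for $\SS_l$ as $\VV\sqcup\PP_2$, where $\VV$ is one of the vertex relations of mass $1/N$ for $\Gamma$. Since $r_l\geq\min(r,s)$, Lemma~\ref{lem:group} gives a decomposition
\[
\SS_l=\QQ_l*\PP'_2*\TT\quad\text{of rank }r_l-\frac{k+r}N,
\]
where $\QQ_l$ is ergodic on $\D(\SS_l)$ and has type $(\VV,(k+r)/N)$. By the same lemma, $\QQ_l$ has type $(\QQ',k/N)$, with $\QQ'$ ergodic of type $(\VV,r/N)$. By Lemma~\ref{lem:gog}(2), $\QQ'$ is a $\Gamma$-relation of mass $1/N$. By Corollary~\ref{cor:act}, $\QQ_l$ is then a $(\Gamma*\FF_k)$-relation of mass $1/N$.

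The same is true of $\frac1N\QQ$. By Section~\ref{ss:ext}, some ergodic extension $\widetilde\QQ_l$ of $\QQ_l$ is stably isomorphic to an extension of $\frac1N\QQ$. So $\widetilde\QQ_l$ has type $(\WW',(k+s)/N)$, where $\WW'$ is a vertex relation of mass $\kappa/N$ for $\Lambda$.

Since $\QQ_l$ is ergodic, Rokhlin's skew product theorem identifies the domain of $\widetilde\QQ_l$ with $\D(\SS_l)\times\Omega'$, for some probability space $\Omega'$. Lift $\PP'_2$ and $\TT$ by the identity on $\Omega'$. By Lemma~\ref{lem:ext}(1), these lifts and $\widetilde\QQ_l$ generate an extension $\SS_{l+1}$ of $\SS_l$. It is ergodic because it contains $\widetilde\QQ_l$. The lift of $\PP'_2$ consists of vertex relations with the same masses as before. By Lemma~\ref{lem:type}(3), $\SS_{l+1}$ has a decomposition with the required core and with rank
\[
r_l-\frac{k+r}N+\frac{k+s}N=r_{l+1}.
\]

\smallskip
d) \emph{Conclusion.} The ergodic relation $\SS_N$ has a decomposition of rank $s=\kappa r_\Lambda$ whose core is a vertex relation of mass $\kappa$ for $\Lambda$. By Lemma~\ref{lem:gog}(2), it is a $\Lambda$-relation of mass $\kappa$. As an extension of $\SS_0$, it is also a $\Gamma$-relation of mass $1$.\endofproof

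\subsection{Proof of the Results of the Introduction}

-- Proof of Theorem~\ref{th:rel}. Necessity is Corollary~\ref{cor:FI}. Sufficiency is trivial if the core is empty. Otherwise the rank $\rho$ is non-negative by Lemma~\ref{lem:type}(5). If $\rho>0$, apply Theorem~\ref{th:real} with any finite relations of total cost $c$. If $\rho=0$, the same lemma shows that the core is stably isomorphic to $\RR$, hence ergodic. There is then a single non-empty $\SS_j$, which is isomorphic to a restriction $\RR|U$, and we slide $\RR$ to $U$.\endofproof

\begin{lemma}\label{lem:vol}
Let $(\Gamma_i)$ and $(\Lambda_j)$ be families of infinite groups. They have free p.m.p. actions with $\coprod_i\RR_{\alpha_i}\simeq\kappa\coprod_j\RR_{\alpha'_j}$ if and only if $\sum_{\Gamma_i\in\CC}\vol(\Gamma_i)=\kappa\sum_{\Lambda_j\in\CC}\vol(\Lambda_j)$ for every ME class $\CC$.
\end{lemma}
Proof: Such a stable isomorphism amounts to invariant partitions $X_i=\coprod_jX_{ij}$ and $Y_j=\coprod_iY_{ij}$ of the underlying spaces, with $\RR_{\alpha_i}|X_{ij}\simeq\kappa\RR_{\alpha'_j}|Y_{ij}$. So the actions exist if and only if there are numbers $x_{ij},y_{ij}\geq0$, with $\sum_jx_{ij}=1$ and $\sum_iy_{ij}=1$, such that for each pair $(i,j)$ either both numbers vanish, or both are positive and $\Gamma_i$ is ME to $\Lambda_j$ with index $\kappa y_{ij}/x_{ij}$. This problem splits according to the ME classes.

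In a unimodular class, the condition reads $x_{ij}\vol(\Gamma_i)=\kappa y_{ij}\vol(\Lambda_j)$. Summing gives the equality of the totals. Conversely, if both totals equal $v\leq\infty$, tile $[0,v)$ by intervals of lengths $\vol(\Gamma_i)$, and also by intervals of lengths $\kappa\vol(\Lambda_j)$. Let the common value of the two sides be the length of the intersection of the $i$-th and $j$-th intervals.

In a non-unimodular class, the set of indices between two given groups is non-empty, stable under multiplication by $\lambda^{\pm1}$ for some $\lambda\neq1$, and convex, by taking weighted disjoint unions of actions. So it is $(0,\infty)$. The numbers then exist exactly when the class occurs on both sides or on neither, as the statement requires.\endofproof

\noindent
-- Proof of Theorem~\ref{th:ME}. Let $\Gamma$ act through its retraction onto $\Gamma_0$ by a treeable free action of $\Gamma_0$. Take the product with a Bernoulli shift, and then an ergodic component. This gives a free ergodic p.m.p. action $\alpha$ of $\Gamma$ with $\alpha|\Gamma_0$ treeable. Its restriction to $\Gamma_0$ has cost $1+\beta_1(\Gamma_0)-\beta_0(\Gamma_0)$ \cite{Gab02}, so $\RR_\alpha$ has type $(\VV,r(\Gamma))$ with $\VV=\coprod_{i\in I}\RR_{\alpha|\Gamma_i}$. Choose $\alpha'$ likewise for $\Lambda$. Then $\kappa\RR_{\alpha'}$ has type $(\VV',\kappa r(\Lambda))$ with $\VV'=\kappa\coprod_{j\in J}\RR_{\alpha'|\Lambda_j}$.

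Suppose $\Gamma\ME\kappa\Lambda$. After replacing $\alpha$ and $\alpha'$ by extensions, which need not be ergodic, we have $\RR_\alpha\simeq\kappa\RR_{\alpha'}$. Corollary~\ref{cor:FI} gives $r(\Gamma)=\kappa r(\Lambda)$ and $\VV\simeq\VV'$. Lemma~\ref{lem:vol} gives the rest of (\ref{eq:inv}).

Conversely, assume (\ref{eq:inv}). By Lemma~\ref{lem:vol} and Section~\ref{ss:ext}, $\VV\approx\VV'$. If $r(\Gamma)=0$, each group is a single factor, and this already says $\Gamma\ME\kappa\Lambda$. If $0<r(\Gamma)<\infty$, both groups are non-trivial free products with an infinite factor, and Theorem~\ref{th:groups}(2) applies.

If $r(\Gamma)=\infty$, put $\Gamma_*=\fp_{i\in I}\Gamma_i$ and $\Lambda_*=\fp_{j\in J}\Lambda_j$. By Corollary~\ref{cor:act} applied to $\RR_\alpha$ and $\RR_{\alpha'}$, the group $\Gamma$ is OE to $\Gamma_**\FF_\infty$ and $\Lambda$ is OE to $\Lambda_**\FF_\infty$. Theorem~\ref{th:groups}(1), applied to $\Gamma_*$ and $\Lambda_*$, gives an ergodic coupling of index $\kappa$ between these two free products. Compose the three ergodic couplings.\endofproof

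\noindent
-- Proof of Theorem~\ref{th:lattices}. The lattices of $\mathrm{SU}(n,1)$ are non-amenable and mutually ME. For $n\geq2$ they have $\beta_1=0$, and $\beta_n$ is a fixed positive multiple of the covolume (see \cite{Gab02}). So they are \MFI, their class is unimodular, and $\vol$ is proportional to the covolume. Apply Theorem~\ref{th:ME}, with ranks $p-1$ and $q-1$.\endofproof

\noindent
-- Proof of Theorem~\ref{th:gen}. Condition 2 clearly implies 1. Assume 1 or 3. The equality of Betti numbers holds in both cases. By Lemmas~\ref{lem:gog}(1) and~\ref{lem:type}, some relation has two types whose cores are vertex relations, of mass $1$ for $\Gamma$ and of mass $\kappa$ for $\Lambda$. Theorem~\ref{th:BL} yields 4.

Assume 4, and let $\PP$ be the common core. Any $\Gamma$-relation of mass $1$ has type $(\VV,r_\Gamma)$ with $\VV\approx\coprod_i\RR_{\alpha_i}$. So some extension of $\VV$ has a decomposition whose core is stably isomorphic to an extension of $\PP$. By Lemmas~\ref{lem:ext}(2) and~\ref{lem:type}(3), some $\Gamma$-relation of mass $1$ has type $(\PP_1,\rho)$ with $\PP_1\approx\PP$. Likewise, some $\Lambda$-relation of mass $\kappa$ has type $(\PP_2,\rho')$ with $\PP_2\approx\PP$. Using Lemma~\ref{lem:ext}(2) once more, we may assume $\PP_1\simeq\PP_2$. By Lemma~\ref{lem:type}(4),
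\[
b_1(\PP_1)+\rho=\beta_1(\Gamma)=\kappa\beta_1(\Lambda)=b_1(\PP_1)+\rho'.
\]
This number is finite, so $\rho=\rho'<\infty$. Theorem~\ref{th:groups} gives both 2 and 3.\endofproof

\begin{remark}
For two free products of infinitely many infinite groups, no hypothesis on the factors is needed: $\Gamma\ME\kappa\Lambda$ if and only if the condition on cores in Theorem~\ref{th:gen}(4) holds. Necessity is Theorem~\ref{th:BL}. For sufficiency, the argument above gives $\Gamma*\FF_\infty\ME\kappa\Lambda*\FF_\infty$ through Theorem~\ref{th:groups}(1), and these two groups are OE to $\Gamma$ and $\Lambda$ by Corollary~\ref{cor:act}.
\end{remark}

\noindent
-- Proof of Corollary~\ref{cor:cancel}. The implication $1\Rightarrow3$ of Theorem~\ref{th:gen}, for $\Gamma*\FF_n$ and $\Lambda*\FF_n$, gives $\beta_1(\Gamma)+n=\beta_1(\Lambda)+n$ and $\Gamma*\FF_\infty\ME1\Lambda*\FF_\infty$. Now apply $3\Rightarrow2$ to $\Gamma$ and $\Lambda$.\endofproof

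\noindent
-- Proof of Corollary~\ref{cor:vN}. The group $\Gamma$ is the free product of an infinite group and a non-trivial group. By \cite[Th.~1.1]{Ioa15}, the crossed product of each of its free ergodic p.m.p. actions has a unique Cartan subalgebra up to unitary conjugacy. So (stable) isomorphism of the crossed products is equivalent to (stable) orbit equivalence of the actions, and Theorem~\ref{th:ME} applies.\endofproof

\begin{thebibliography}{DHKT26}

\bibitem[Alv10]{Alv10} A.~Alvarez. Th\'eor\`eme de Kurosh pour les relations d'\'equivalence bor\'eliennes. \emph{Ann. Inst. Fourier} 60, 2010.

\bibitem[AG12]{AG12} A.~Alvarez and D.~Gaboriau. Free products, orbit equivalence and measure equivalence rigidity. \emph{Groups Geom. Dyn.} 6, 2012. Numbering as in arXiv:0806.2788.

\bibitem[BL36]{BL36} R.~Baer and F.~Levi. Freie Produkte und ihre Untergruppen. \emph{Compositio Math.} 3, 1936.

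\bibitem[DHKT26]{DHKT26} G.~Dumas, J.~Huang, S.~Kunnawalkam Elayavalli and L.~Teryoshin. On free components of Artin and Coxeter groups. arXiv:2604.20184.

\bibitem[EH24]{EH24} A.~Escalier and C.~Horbez. Graph products and measure equivalence: classification, rigidity, and quantitative aspects. arXiv:2401.04635.

\bibitem[Fur99]{Fur99} A.~Furman. Orbit equivalence rigidity. \emph{Ann. of Math.} 150, 1999.

\bibitem[Gab00]{Gab00} D.~Gaboriau. Co\^ut des relations d'\'equivalence et des groupes. \emph{Invent. Math.} 139, 2000.

\bibitem[Gab02]{Gab02} D.~Gaboriau. Invariants $\ell^2$ de relations d'\'equivalence et de groupes. \emph{Publ. Math. IH\'ES} 95, 2002.

\bibitem[Gab05]{Gab05} D.~Gaboriau. Examples of groups that are measure equivalent to the free group. \emph{Ergodic Theory Dynam. Systems} 25, 2005.

\bibitem[Hjo06]{Hjo06} G.~Hjorth. A lemma for cost attained. \emph{Ann. Pure Appl. Logic} 143, 2006.

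\bibitem[Ioa15]{Ioa15} A.~Ioana. Cartan subalgebras of amalgamated free product II$_1$ factors. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.

\bibitem[KM04]{KM04} A.~S. Kechris and B.~D. Miller. \emph{Topics in orbit equivalence}. Lecture Notes in Math. 1852, Springer, 2004.

\bibitem[MT17]{MT17} B.~D. Miller and A.~Tserunyan. Edge sliding and ergodic hyperfinite decomposition. arXiv:1704.06019.

\bibitem[PW02]{PW02} P.~Papasoglu and K.~Whyte. Quasi-isometries between groups with infinitely many ends. \emph{Comment. Math. Helv.} 77, 2002.

\bibitem[Ser77]{Ser77} J.-P. Serre. \emph{Arbres, amalgames, $\mathrm{SL}_2$}. Ast\'erisque 46, 1977.

\bibitem[Tse22]{Tse22} A.~Tserunyan. Pointwise ergodic theorem for locally countable quasi-pmp graphs. \emph{J. Mod. Dyn.} 18, 2022.

\bibitem[TW24]{TW24} R.~Tucker-Drob and K.~Wr\'obel. Measurable splittings and the measured group theoretic structure of wreath products. arXiv:2410.11754.

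\end{thebibliography}

\end{document}
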